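\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\TO}{\operatorname{Top}/O}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Exotic Smooth Structures on Rank One Manifolds]{Negatively Curved Exotic Smooth Structures on Rank One Locally Symmetric Manifolds of Dimension $m\ge 6$}
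\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every rank one symmetric space of noncompact type and of dimension $m\ge 6$ has a closed quotient with a negatively curved exotic smooth structure. Outside the real hyperbolic case the sectional curvatures can be taken in $[-4-\eps,-1+\eps]$, and $\eps$ cannot be zero. For the complex and quaternionic hyperbolic spaces, such examples were known only in particular dimensions. We construct concordance classes of smooth structures supported near totally geodesic submanifolds, realize them by pinched metrics, and separate their orbits under the group of self-homeomorphisms. When $m\ge 8$ is even and $m+2$ is not a power of two, we prove more: every quotient of finite volume, compact or not, has finite covers with arbitrarily many pairwise non-diffeomorphic negatively curved smooth structures. This applies to all quaternionic and Cayley hyperbolic manifolds.
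\end{abstract}
\maketitle

\section{Introduction}

A rank one locally symmetric manifold is a manifold $M=\Gamma\backslash X$ of finite volume, where $X$ is one of the hyperbolic spaces $\R H^n$, $\CC H^n$, $\mathbb{H}H^n$ ($n\ge 2$) or $\mathbb{O}H^2$. In dimension at least three, $M$ is determined among such manifolds by its fundamental group \cite{Mos73,Pra73}. Lawson and Yau asked whether closed negatively curved manifolds are at least determined up to diffeomorphism by their fundamental groups. Farrell and Jones \cite{FJ89} found counterexamples homeomorphic to real hyperbolic manifolds, and by \cite{Ont94,FJO98} these exist in every dimension $m\ge 6$.

For the other geometries, the problem of finding negatively curved exotic smooth structures in every dimension has remained open (see \cite{FJO07} for a survey). They were constructed for $\CC H^n$ with $n=4$ or $n=4j+1\ge5$ by Farrell and Jones \cite{FJ94}, and with $n=7,8$ by Kasilingam \cite{Kas15}. Aravinda and Farrell treated $\mathbb{O}H^2$ \cite{AF03} and $\mathbb{H}H^n$ with $n=2,4,5$ \cite{AF04}. Recently, Basu and Biswas \cite{BB26} obtained further examples using higher real $K$-theory. The method in these works is to form a connected sum $M\#\Sigma$ with a homotopy sphere and to compare it with the dual projective space. It gives at most $|\Theta_m|$ smooth structures on a closed manifold, and no new ones on a noncompact manifold. Since $\Theta_6=\Theta_{12}=0$, it gives nothing for $\CC H^3$, $\CC H^6$ or $\mathbb{H}H^3$.

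In this paper, we solve the problem in all dimensions $m\ge 6$. We normalize the sectional curvatures of $X$ to fill the set $I_X$, where $I_X=\{-1\}$ for $X=\R H^n$ and $I_X=[-4,-1]$ otherwise. For $0<\eps<1$, a metric is called \emph{$\eps$-pinched} if all its sectional curvatures lie within $\eps$ of $I_X$.

\begin{thma}
Let $X$ be a rank one symmetric space of noncompact type and of dimension $m\ge 6$. For every $\eps$, there are a closed manifold $M=\Gamma\backslash X$ and an $\eps$-pinched Riemannian manifold that is homeomorphic but not diffeomorphic to $M$.
\end{thma}

(See Theorem~\ref{all}.) In most even dimensions, both the commensurability class and a lower bound for the number of smooth structures can be prescribed, and cusps are allowed.

\begin{thmb}
Let $M$ be a rank one locally symmetric manifold, not necessarily compact, of even dimension $m\ge 8$, where $m+2$ is not a power of $2$. For every $r\ge1$ and every $\eps$, there are a finite cover $M'$ of $M$ and complete $\eps$-pinched Riemannian manifolds $W_1,\dots,W_r$ of finite volume such that:
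\begin{enumerate}
\item each $W_i$ is homeomorphic to $M'$;
\item no two of $M',W_1,\dots,W_r$ are diffeomorphic.
\end{enumerate}
\end{thmb}

(See Theorem~\ref{many}.) The hypothesis holds for all quaternionic and Cayley hyperbolic manifolds, and in every complex dimension $n\ge 4$ for which $n+1$ is not a power of $2$. To our knowledge, noncompact examples were previously known only in the real hyperbolic case \cite{FJ93}. Combining Theorem~A with rigidity theorems for harmonic maps shows that its curvature bounds are optimal.

\begin{thmc}
Let $X\ne\R H^n$, and let $W$ be an exotic manifold given by Theorem~A.
\begin{enumerate}
\item $W$ has no metric with sectional curvatures in $[-4,-1]$.
\item If $X=\CC H^n$, then $W$ has no K\"ahler structure.
\item If $X=\mathbb{H}H^n$ or $\mathbb{O}H^2$, then $W$ has no metric with nonpositive curvature operator.
\end{enumerate}
\end{thmc}

(See Corollary~\ref{sharp}.) Kasilingam classifies the smooth structures on $\CC P^n$ for $5\le n\le 8$ \cite{Kas26}. He computes $[\CC P^n,\TO]$ cell by cell and then passes to orbits of self-homeomorphisms. Classes that originate below the top cell give exotic structures on $\CC P^6$, although $\Theta_{12}=0$. Like him, we pass to orbits, and our classes on the noncompact duals also originate below the top cell. The lower cell is the normal sphere of a totally geodesic submanifold (Section~\ref{sec:conc}), and the resulting structures carry pinched metrics once the submanifold has a wide embedded tube (Section~\ref{sec:metric}). Closed geodesics give Theorem~B (Section~\ref{sec:orbits}), and real forms give the remaining cases of Theorem~A (Section~\ref{sec:real}).

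Several ingredients are borrowed. In real hyperbolic manifolds, smooth structures were altered along closed geodesics in \cite{FJ93} and along hypersurfaces in \cite{Ont94,FJO98}, and the slow interpolation of warped metrics is from \cite{FJ89}. Pinched deformations from a non-real hyperbolic metric to a real one occur around points in \cite{FJ94,AF03}, and around complex hypersurfaces in \cite{Min23}. The model spaces in Lemma~\ref{model} belong to the class studied in \cite{EH96}. Producing mod $p$ homology by strong approximation is the idea of the Lubotzky alternative \cite{LS03}, and detecting a geodesic cycle by a complementary one is due to Millson and Raghunathan \cite{MR81}.

\subsection*{Notation}
\begin{itemize}
\item $X$ has real dimension $m$, and $G$ is the identity component of $\Isom(X)$. We write $X=G/K$, with base point $o$. The Lie algebras of $G$ and $K$ are $\mathfrak g$ and $\mathfrak k$.
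\item $\Theta_k$ is the group of homotopy $k$-spheres. The space $\TO$ is an infinite loop space \cite{BV73}. Its only nonzero homotopy group below degree $7$ is $\pi_3=\Z/2$, and $\pi_k(\TO)=\Theta_k$ is finite for $k\ge 7$ \cite{KM63,KS77}.
\item $SF$ is the monoid of stable self-maps of spheres of degree one. The spaces $F/O$ and $F/\operatorname{Top}$ classify smooth and topological normal invariants.
\item Suppose that a torsion-free discrete group $\Lambda\subset G$ acts cocompactly on a complete totally geodesic submanifold $Y\subset X$ of codimension at least $2$. We put $Z=\Lambda\backslash Y$, and write $T_R(Z)$ for the closed $R$-neighbourhood of $Z$ in $\Lambda\backslash X$. For $\Lambda\subset\Gamma$, we say that $T_R(Z)$ \emph{embeds} in $\Gamma\backslash X$ if the covering $\Lambda\backslash X\to\Gamma\backslash X$ is injective on it.
\end{itemize}

\section{Concordance Classes Supported near a Submanifold}\label{sec:conc}

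\begin{definition}
Let $M$ be a smooth manifold without boundary. Two smooth structures on its underlying topological manifold are \emph{concordant} if they are the two ends of a smooth structure on $M\times[0,1]$. We write $\mathcal C(M)$ for the set of concordance classes, and $M_\xi$ for $M$ equipped with a structure in the class $\xi$.
\end{definition}

\begin{theorem}[Kirby and Siebenmann {\cite[Essays I and IV]{KS77}}]\label{KS}\leavevmode
\begin{itemize}
\item[(i)] If $\dim M\ge5$, then concordant structures are diffeomorphic, and there is a bijection $\mathcal C(M)\cong[M,\TO]$ sending the given structure to $0$. It is natural for local diffeomorphisms. It also has a relative form, in which structures that are standard near a closed set correspond to maps that are constant near that set.
\item[(ii)] Let $N$ be a closed smooth manifold with $\dim N\ge5$. A smooth structure on $N\times[0,1]$ that is standard near the boundary is diffeomorphic to the product structure, by a diffeomorphism equal to the identity near $N\times\{0\}$.
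\end{itemize}
\end{theorem}

We will only use elements of $\pi_*(\TO)$ that are visible in ordinary cohomology. This allows us to avoid computing the attaching maps of $M$.

\begin{lemma}\label{visible}
Let $k\ge3$ be odd, and assume that $k+3$ is not a power of $2$. There are a prime $p$, an element $\sigma\in\pi_k(\TO)$ and a class $\kappa\in H^k(\TO;\F_p)$ with the following properties.
\begin{itemize}
\item[(i)] $\langle\kappa,\sigma\rangle=1$.
\item[(ii)] Let $\nu$ be an oriented $k$-plane bundle over a closed connected manifold $Z$. Suppose either that $\nu$ is trivial, or that $k\equiv3\pmod4$ and $\dim Z\le k$. Then $\sigma$ extends from the fibre sphere to the Thom space of $\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\nu$ is trivial, then the Thom space retracts onto the fibre sphere, and (ii) holds for any $\sigma$.

For $k=3$, take $p=2$. Both assertions follow because $\TO\to K(\Z/2,3)$ is $7$-connected.

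Let $k=4l-1\ge7$. The order of $bP_{4l}\subset\Theta_k$ is divisible by $2^{2l-1}-1$ \cite{KM63}. By Zsigmondy's theorem \cite{Zsi92}, there is a prime $p$ modulo which $2$ has order exactly $2l-1$. Then $p$ divides $|\Theta_k|$. Also $p\equiv1\pmod{4l-2}$, so $p\ge k$.

Since $\TO$ is simply connected with finite homotopy groups, its localization at $p$ is a direct factor. This localization is the infinite loop space of a $6$-connected spectrum. The $p$-local stable stems vanish in degrees $1,\dots,2p-4$, so a $p$-local spectrum with homotopy in degrees $7,\dots,2p+3$ is a product of Eilenberg--Mac Lane spectra. The Postnikov section of $(\TO)_{(p)}$ through degree $2p+3$ is therefore
\begin{equation}\label{split}
\prod_{i=7}^{2p+3}K\bigl((\Theta_i)_{(p)},i\bigr).
\end{equation}
Choose an epimorphism $\Theta_k\to\F_p$ and a $p$-primary element $\sigma$ mapping to $1$. The factor $i=k$ of \eqref{split} gives $\kappa$. The Thom class extends $\sigma$ to a map from the Thom space into this factor. That map lifts to $\TO$, since the Thom space has dimension at most $2k<2p+3$.

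Finally, let $k\equiv1\pmod4$ and $p=2$. Brumfiel, Madsen and Milgram \cite{BMM73} proved the following: if $k+3$ is not a power of $2$, there is a Kervaire class $\mathcal K\in H^{k+1}(F/\operatorname{Top};\F_2)$ that is nonzero on $\pi_{k+1}(F/\operatorname{Top})=\Z/2$ and pulls back to zero on $SF$ and on $F/O$. A null-homotopy of $\mathcal K$ on $F/O$ gives a map from the homotopy fibre $\TO$ of $F/O\to F/\operatorname{Top}$ to $K(\F_2,k)$. Call it $\kappa$. Its composite with $\Omega(F/\operatorname{Top})\to\TO$ is $\Omega\mathcal K$. Hence (i) holds when $\sigma$ is the image of the generator of $\pi_{k+1}(F/\operatorname{Top})$, that is, the Kervaire sphere.
\end{proof}

From now on we fix $p$, $\sigma$ and $\kappa$ for each such $k$.

\begin{proposition}\label{reglue}
Let $k$, $Z$ and $\nu$ be as in Lemma~\ref{visible}(ii). Assume that $\nu$ has a nowhere zero section and that $k+\dim Z\ge6$. Let $T$ be the disk bundle of $\nu$ and let $N=\partial T$. There is a diffeomorphism $\phi$ of $N$ with the following property. Whenever $T$ is embedded in a manifold $M$ of the same dimension, there is $\xi\in[M,\TO]$ such that:
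\begin{itemize}
\item[(i)] $M_\xi$ is diffeomorphic to $T\cup_\phi(M\setminus\operatorname{int}T)$;
\item[(ii)] $\xi^*\kappa\in H^k(M;\F_p)$ is the image of the Thom class of $\nu$, that is, the class dual to $Z$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\overline\sigma\colon T/N\to\TO$ extend $\sigma$, and let $\xi$ be its composite with the collapse map $M\to T/N$. By Lemma~\ref{visible}(i), $\overline\sigma^*\kappa$ is the Thom class. This gives (ii).

Write $T=T'\cup(N\times[0,1])$, where $T'$ is a smaller disk bundle. The section deforms $Z$ into $N$, so $T'\to T/N$ is null-homotopic. By homotopy extension, we may assume that $\overline\sigma$ is constant near $T'$ as well as near $N$. By Theorem~\ref{KS}(i), $\xi$ is then represented by a structure that differs from the given one only inside $N\times[0,1]$, and the structure on this collar does not depend on $M$. Theorem~\ref{KS}(ii) identifies the new collar with a product. The resulting identification of its two ends is the required $\phi$.
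\end{proof}

\section{Pinched Metrics on the Reglued Manifolds}\label{sec:metric}

In this section, we show that regluing a tube by an arbitrary diffeomorphism is compatible with $\eps$-pinching. We begin with a family of homogeneous models.

Fix a unit vector in $T_oX$, and let $H\in\mathfrak g$ be the corresponding infinitesimal transvection. The eigenspaces of $\operatorname{ad}H$ give a grading $\mathfrak g=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2$. Put $\mathfrak v=\mathfrak g_{-1}$ and $\mathfrak z=\mathfrak g_{-2}$, so that $\mathfrak z=0$ exactly when $X$ is real hyperbolic. The projection $\mathfrak g\to\mathfrak g/\mathfrak k$ identifies $T_oX$ with the orthogonal sum $\R H\oplus\mathfrak v\oplus\mathfrak z$. The corresponding solvable group, with its left-invariant metric, is isometric to $X$. Define $\omega$ and $j$ by
\[
[u,v]=2\omega(u,v),\qquad \langle j_zu,v\rangle=\langle z,\omega(u,v)\rangle\qquad(u,v\in\mathfrak v,\ z\in\mathfrak z).
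\]
In our normalization $j_z^2=-|z|^2$ (see \cite{BTV95}).

Let $S(c,\lambda)$ be the simply connected Lie group with left-invariant metric defined on the same inner product space by the brackets
\[
[H,u]=-u,\qquad[H,z]=-\lambda z,\qquad[u,v]=2c\,\omega(u,v),\qquad[\mathfrak z,\mathfrak v\oplus\mathfrak z]=0 .
\]
The Jacobi identity holds if $\lambda=2$ or $c=0$, and $S(1,2)=X$.

\begin{lemma}\label{model}
The sectional curvatures of the following spaces lie in $I_X$:
\begin{itemize}
\item[(i)] $S(0,\lambda)$ for $1\le\lambda\le2$;
\item[(ii)] $S(c,2)$ for $0\le c\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\mathfrak z=0$, all these spaces equal $X$, so assume $\mathfrak z\ne0$. The curvature operator of $S(0,\lambda)$ is diagonal with eigenvalues among $-1$, $-\lambda$ and $-\lambda^2$. This proves (i).

For (ii), consider the nilpotent subgroup with Lie algebra $\mathfrak v\oplus\mathfrak z$. Its shape operator $D$ is $1$ on $\mathfrak v$ and $2$ on $\mathfrak z$. For $U=u+z$ and $V=v+w$, where $u,v\in\mathfrak v$ and $z,w\in\mathfrak z$, its intrinsic connection is
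\[
\nabla_UV=c\bigl(\omega(u,v)-j_wu-j_zv\bigr).
\]
Write $\omega=\omega(u,v)$ and put
\[
\mu=|u\otimes w-v\otimes z|^2,\qquad\tau=\langle j_zu,j_wv\rangle-\langle z,w\rangle\langle u,v\rangle .
\]
Using $j_zj_w+j_wj_z=-2\langle z,w\rangle$, we find that the intrinsic curvature form of the pair $U,V$ is
\[
c^2\bigl(-3|\omega|^2+|j_wu+j_zv|^2-4\langle j_zu,j_wv\rangle\bigr)=c^2\bigl(-3|\omega|^2+\mu-6\tau\bigr),
\]
and that $\langle(\nabla_UD)V-(\nabla_VD)U,V\rangle=-3c\langle\omega,w\rangle$. The Gauss, Codazzi and Riccati equations now give, for the curvature tensor $\mathcal R$ of $S(c,2)$,
\begin{align*}
\langle\mathcal R(U,V)V,U\rangle&=c^2\bigl(-3|\omega|^2+\mu-6\tau\bigr)-|u\wedge v|^2-2\mu-4|z\wedge w|^2,\\
\langle\mathcal R(U,V)V,H'\rangle&=-3c\langle\omega,w\rangle,\\
\langle\mathcal R(H',V)V,H'\rangle&=-|v|^2-4|w|^2,
\end{align*}
where $H'$ is a fixed one of the two unit normals $\pm H$.

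Every plane has a basis of the form $P=aH'+U$, $V$. Its squared area is
\[
A=a^2|v|^2+a^2|w|^2+|u\wedge v|^2+\mu+|z\wedge w|^2 .
\]
Combining the three formulas, we obtain
\begin{equation}\label{curv}
-\langle\mathcal R(P,V)V,P\rangle=A+3Q_c+(1-c^2)\mu,\qquad Q_c=|c\omega+aw|^2+|z\wedge w|^2+2c^2\tau .
\end{equation}
Since $S(1,2)=X$, we have $0\le Q_1\le A$ for all $a,u,v,z,w$. We must show that
\[
0\le3Q_c+(1-c^2)\mu\le3A .
\]

If $\tau\ge0$, then clearly $Q_c\ge0$. If $\tau<0$, then $Q_c\ge|c\omega+aw|^2+|z\wedge w|^2+2c\tau$. The right side is $Q_1$ with $u$ replaced by $cu$, so it is nonnegative. This proves the first inequality.

For the second, note that $\tau$ is linear in $z$ and vanishes when $z$ and $w$ are linearly dependent. Negating the component of $z$ orthogonal to $w$ therefore changes the sign of $\tau$, and it leaves every other term of \eqref{curv} unchanged. So it suffices to treat the case $\tau\ge0$. Then $Q_c$ is convex in $c$. Since $Q_0+\mu\le A$, we get
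\[
3Q_c+(1-c^2)\mu\le3cQ_1+(1-c)(3Q_0+2\mu)\le3A .\qedhere
\]
\end{proof}

\begin{theorem}\label{metric}
Let $Z=\Lambda\backslash Y$ be as in the Notation, and let $\phi$ be any diffeomorphism of $N=\partial T_1(Z)$. For every $\eps$ there is $R>1$ with the following property. If $T_R(Z)$ embeds in $M=\Gamma\backslash X$, then
\[
T_1(Z)\cup_\phi\bigl(M\setminus\operatorname{int}T_1(Z)\bigr)
\]
has an $\eps$-pinched metric that agrees with the metric of $M$ outside $T_R(Z)$.
\end{theorem}

\begin{proof}
The outward normal flow identifies $(\Lambda\backslash X)\setminus\operatorname{int}T_1(Z)$ with $N\times[0,\infty)$. Regluing by $\phi$ at any level $N\times\{t\}$ gives the same manifold. It is therefore enough to construct the metric on the reglued $\Lambda\backslash X$, changing the original metric only for $t$ in a bounded interval.

\medskip\noindent
\emph{Step 1: the metric of the tube.} Locally on $N$, choose a smooth map $s$ to $G$ such that $s(x)$ takes $(o,H)$ to a lift of $x$ with its outward unit normal. The point $(x,t)$ is represented by $s(x)\exp(tH)\cdot o$. Decompose $s^{-1}ds=\sum_i\vartheta_i$, where $\vartheta_i$ has values in $\mathfrak g_i$. The Maurer--Cartan form pulls back under $s\exp(tH)$ to $H\,dt+\sum_ie^{-it}\vartheta_i$.

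Now project to $T_oX$. The form $\vartheta_0$ projects to zero, because $H$ is normal to $N$. For $i=1,2$, put $\theta_i=\vartheta_{-i}$, and let $\theta_i'$ be the projection of $\vartheta_i$, which also has values in $\mathfrak g_{-i}$. The metric is
\begin{equation}\label{tube}
dt^2+|e^t\theta_1+e^{-t}\theta_1'|^2+|e^{2t}\theta_2+e^{-2t}\theta_2'|^2 .
\end{equation}
The pair $(\theta_1,\theta_2)$ is a coframe on $N$. Indeed, a vector in its kernel would have length tending to $0$ as $t\to\infty$, whereas the normal flow from the convex hypersurface $N$ does not decrease lengths. The degree $-2$ part of the Maurer--Cartan equation reads
\begin{equation}\label{MC}
d\theta_2=-\tfrac12[\theta_1,\theta_1]-[\vartheta_0,\theta_2].
\end{equation}
Another choice of $s$ changes $\theta_i$ and $\theta_i'$ by one and the same orthogonal transformation of $\mathfrak g_{-i}$. Hence the metrics written below are globally defined.

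\medskip\noindent
\emph{Step 2: a curvature estimate.} Let $\delta>0$ be small and let $t_0$ be large. Consider smooth functions $b(t)$ such that
\begin{equation}\label{b}
0\le b\le t,\qquad-\delta\le b'\le1,\qquad|b''|\le\delta,\qquad\min\bigl(|b'|,e^{-b}\bigr)\le\delta .
\end{equation}
Let $f(t)\in[0,1]$ be a cutoff function whose first two derivatives are bounded by a fixed constant, and which vanishes wherever $b\ne0$. For $t\ge t_0$, consider the metric with orthonormal coframe
\begin{equation}\label{coframe}
dt,\qquad\eta_1=e^t\theta_1+fe^{-t}\theta_1',\qquad\eta_2=e^{2t-b}\theta_2+fe^{-2t}\theta_2' .
\end{equation}
We write $O(e^{-t})$ for a form whose coefficients in this coframe, together with their first derivatives along the dual frame, are bounded by a constant times $e^{-t}$. The constant may depend on a fixed finite collection of local maps $s$, but not on $\delta$, $t_0$ or $b$. Since $2t-b\ge t$, every fixed $1$-form on $N$ is $O(e^{-t})$, and every fixed $2$-form is $O(e^{-2t})$. Using \eqref{MC}, we obtain
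\begin{align*}
d\eta_1&=dt\wedge\eta_1+O(e^{-t}),\\
d\eta_2&=(2-b')\,dt\wedge\eta_2-\tfrac12e^{-b}[\eta_1,\eta_1]+O(e^{-t}).
\end{align*}

The main terms are the structure equations of $S(c,\lambda)$ with $c=e^{-b}$ and $\lambda=2-b'$. By \eqref{b}, the derivatives of $c$ and $\lambda$ are at most $\delta$ in absolute value, and $(c,\lambda)$ is always within $\delta$ of one of the pairs in Lemma~\ref{model}. In an orthonormal frame, the curvature tensor is a universal polynomial in the structure functions and their first derivatives. So at each point the curvature tensor differs from that of a space in Lemma~\ref{model} by at most a constant times $\delta+e^{-t_0}$. We fix $\delta$ and $t_0$ so that all the metrics \eqref{coframe} are $\eps$-pinched.

\medskip\noindent
\emph{Step 3: creating a warped product region.} Take $f=1$ and $b=0$ for $t\le t_0$, and let $f$ decrease to $0$ on $[t_0,t_0+1]$. Then vary $b$ as follows, always keeping $|b''|\le\delta$. Raise $b'$ to $\delta$, and keep it there until $e^{-b}\le\delta$. Raise $b'$ to $1$, and keep it there on an interval $[t_1,t_1+L]$, where $L$ will be chosen below. Lower $b'$ to $-\delta$, keep it there until $b$ is small, and bring $b$ and $b'$ to $0$ together. Finally, let $f$ increase to $1$ on an interval of length one.

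The conditions \eqref{b} hold throughout. The resulting metric is $\eps$-pinched and equals \eqref{tube} outside a bounded interval. On $[t_1,t_1+L]$, the function $t-b$ is a constant $\beta$, and the metric is
\[
dt^2+e^{2t}g,\qquad g=|\theta_1|^2+e^{2\beta}|\theta_2|^2 .
\]
Neither $t_1$ nor $g$ depends on $L$.

\medskip\noindent
\emph{Step 4: regluing.} Choose a smooth path $g_x$, $0\le x\le1$, of metrics on $N$, equal to $g$ for $x\le1/2$ and to $\phi^*g$ near $x=1$. On $[t_1,t_1+L]$, replace the metric by
\[
dt^2+e^{2t}g_{(t-t_1)/L}.
\]
This changes nothing on the first half of the interval. On the second half, multiply local orthonormal coframes for the path $g_x$ by $e^t$. The resulting structure functions and their derivatives differ from those of $\R H^m$ by at most a constant times $L^{-1}+e^{-L/2}$, where the constant is independent of $L$. For large $L$, the sectional curvatures there are thus within $\eps$ of $-1$.

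Cut at $t=t_1+L$ and glue the inner piece to the outer piece by $\phi$. The two metrics fit together smoothly. Any $R$ for which the interior of $T_R(Z)$ contains the modified region has the required property.
\end{proof}

The embedding hypothesis will be verified by the following standard observation.

\begin{lemma}\label{separate}
Let $Z=\Lambda\backslash Y$, where $\Lambda$ lies in a torsion-free lattice $\Gamma$. Let $\Gamma_a$ be a decreasing sequence of normal subgroups of finite index in $\Gamma$ with $\bigcap_a\Lambda\Gamma_a=\Lambda$. Then, for each $R$, the tube $T_R(Z)$ embeds in $\Lambda\Gamma_a\backslash X$ for all large $a$.
\end{lemma}

\begin{proof}
Since $Z$ is compact and $\Gamma$ acts properly, the elements $g\in\Gamma$ with $d(Y,gY)\le2R$ form finitely many double cosets $\Lambda g\Lambda$. For large $a$, the only one that meets $\Lambda\Gamma_a$ is $\Lambda$.
\end{proof}

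\section{Diffeomorphism Classes of Smooth Structures on Finite Covers}\label{sec:orbits}

In this section, we prove Theorem~B. Diffeomorphism classes correspond to orbits of self-homeomorphisms on $\mathcal C(M)$. As in \cite{FJ89,FJ93}, rigidity reduces this action to that of the isometry group.

\begin{theorem}[Farrell and Jones \cite{FJ98}]\label{FJ}
Let $V$ be a compact aspherical manifold of dimension at least $5$ whose fundamental group is isomorphic to a discrete subgroup of some $GL_d(\R)$. Then $\operatorname{Wh}(\pi_1V)=0$. Moreover, a homotopy equivalence from a compact manifold to $V$ that restricts to a homeomorphism of the boundaries is homotopic, relative to the boundary, to a homeomorphism.
\end{theorem}

\begin{proposition}\label{orbits}
Let $M$ be a rank one locally symmetric manifold of dimension $m\ge6$, and let $\xi,\xi'\in[M,\TO]$. Then $M_\xi$ and $M_{\xi'}$ are diffeomorphic if and only if $\xi=g^*\xi'$ for some isometry $g$ of $M$. In particular, $M_\xi$ is diffeomorphic to $M$ only if $\xi=0$.
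\end{proposition}

\begin{proof}
Sufficiency follows from Theorem~\ref{KS}(i). Conversely, let $h\colon M_\xi\to M_{\xi'}$ be a diffeomorphism, regarded as a self-homeomorphism of $M$. By Mostow--Prasad rigidity \cite{Mos73,Pra73}, $h$ is homotopic to an isometry $g$. Replacing $\xi'$ by $g^*\xi'$, we may assume that $h$ is homotopic to the identity. We must show that $\xi=\xi'$.

Suppose that $M$ is closed. Theorem~\ref{FJ}, applied to $M\times[0,1]$, replaces the homotopy by a self-homeomorphism of $M\times[0,1]$ whose ends are $h$ and the identity. Pulling back the structure $M_{\xi'}\times[0,1]$ along it gives a concordance from $\xi$ to $\xi'$.

In general, $M=V\cup(\partial V\times[0,\infty))$ with $V$ compact. The components of $\partial V$ are aspherical, and their fundamental groups represent the distinct conjugacy classes of maximal parabolic subgroups, which are self-normalizing \cite{GR70}. For large $t$, the region between $h(\partial V)$ and $\partial V\times\{t\}$ lies between two collars of the ends, so it is an $h$-cobordism. It is a topological product, since the Whitehead groups vanish. After an isotopy of $h$, which changes the pulled-back structure only by a concordance, we may therefore assume that $h(V)=V$.

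Since $h$ is homotopic to the identity, it preserves each component $B$ of $\partial V$. The track of a base point of $B$ under the homotopy, closed up by a path in $B$, normalizes $\pi_1B$ and hence lies in $\pi_1B$. By asphericity, the homotopy can be deformed to one of maps of the pair $(V,\partial V)$. Apply Theorem~\ref{FJ} first to $\partial V\times[0,1]$ and then to $V\times[0,1]$. As in the closed case, $\xi$ and $\xi'$ agree on $\operatorname{int}V$. The inclusion $\operatorname{int}V\subset M$ is a homotopy equivalence, so $\xi=\xi'$.
\end{proof}

The isometry group of a finite cover may be large. We control its action through characters that come from different primes.

\begin{lemma}\label{characters}
Let $\Gamma\subset\Isom(X)$ be a lattice, where $m\ge8$. Let $p$ be a prime and let $r\ge1$. There are a torsion-free subgroup $\Gamma_1\subset\Gamma\cap G$ of finite index, an epimorphism
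\[
(\chi_1,\dots,\chi_r)\colon\Gamma_1\longrightarrow\F_p^{\,r},
\]
and normal subgroups $\Gamma_1\supset\Gamma_2\supset\cdots$ of $\Gamma_1$ such that:
\begin{itemize}
\item[(i)] each index $[\Gamma_1:\Gamma_a]$ is finite and prime to $p$, and $\bigcap_a\Gamma_a=1$;
\item[(ii)] each $\chi_j$ vanishes on all parabolic elements;
\item[(iii)] every isometry of $\Gamma_a\backslash X$ preserves each of the lines $\F_p\chi_j\subset H^1(\Gamma_a;\F_p)$.
\end{itemize}
\end{lemma}

\begin{proof}
We pass freely to subgroups of finite index, and assume $\Gamma\subset G$. By local rigidity, $\Ad\Gamma$ has entries in a number field with respect to a suitable basis of $\mathfrak g$ \cite{GR70,Rag72}. Restriction of scalars and finite generation give an embedding $\Gamma\subset GL_d(\Z[1/\Delta])$ for some integers $d$ and $\Delta$. Choose a prime $\ell\nmid2p\Delta$, and replace $\Gamma$ by its congruence subgroup of level $\ell$. Then no element has a root of unity other than $1$ as an eigenvalue. In particular, $\Gamma$ is torsion-free. Every parabolic element has a unipotent power \cite{GR70}, so it is now unipotent.

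We may assume that the Zariski closure $\mathbf G$ of $\Gamma$ in $GL_d$ is connected. Over $\CC$, our representation is a sum of Galois conjugates of $\Ad$. By the Borel density theorem, the image of $\mathbf G$ in each summand is simple. Hence $\mathbf G$ is semisimple. Let $\widetilde{\mathbf G}$ be its simply connected cover. The cokernel of $\widetilde{\mathbf G}(\Q)\to\mathbf G(\Q)$ is abelian of finite exponent. So the preimage $\widetilde\Gamma\subset\widetilde{\mathbf G}(\Q)$ of $\Gamma$ is finitely generated and Zariski dense.

The strong approximation theorem \cite{Wei84,Nor87} states that such a group $\widetilde\Gamma$ maps onto $\prod_{j=1}^r\widetilde{\mathbf G}(\F_{q_j})$ whenever $q_1,\dots,q_r$ are distinct and sufficiently large primes. Choose them with $q_j\equiv1\pmod p$. The image of $\widetilde{\mathbf G}(\F_{q_j})$ in $GL_d(\F_{q_j})$ contains a copy of $SL_2(\F_{q_j})$ or $PSL_2(\F_{q_j})$, and hence a subgroup $C_j$ of order $p$. Let $\Gamma_1$ consist of the elements of $\Gamma$ whose reduction modulo $q_j$ lies in $C_j$ for every $j$. The reductions define an epimorphism $(\chi_j)\colon\Gamma_1\to\prod_jC_j\cong\F_p^{\,r}$.

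Let $\Gamma_a$ be the congruence subgroup of level $\ell^a$ in $\Gamma_1$. Its index is a power of $\ell$, which gives (i). The reduction of a unipotent element modulo $q_j$ has order a power of $q_j$, which gives (ii).

An isometry of $\Gamma_a\backslash X$ acts on $\Gamma_a$ through conjugation by an element of $\Isom(X)$. This automorphism extends to a $\Q$-linear automorphism of the $\Q$-span of $\Ad\Gamma_a$, and that span is identified with the $\Q$-span of $\Gamma_a$ in the algebra of rational $d\times d$ matrices. The automorphism is therefore continuous for the $q_j$-adic topology. A homomorphism $\Gamma_a\to\F_p$ that is continuous for this topology vanishes on the congruence subgroup of level $q_j^e$ for some $e$. It then vanishes on that of level $q_j$, because the quotient of the two is a $q_j$-group. Thus $\F_p\chi_j$ is precisely the space of $q_j$-adically continuous homomorphisms, and (iii) follows.
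\end{proof}

\begin{theorem}\label{many}
Let $M=\Gamma\backslash X$ have finite volume, where $m\ge8$ is even and $m+2$ is not a power of $2$. Given $r$ and $\eps$, there are a finite cover $M'$ and classes $\xi_1,\dots,\xi_r\in\mathcal C(M')$ such that:
\begin{itemize}
\item[(i)] each $M'_{\xi_i}$ has an $\eps$-pinched metric that is isometric to the metric of $M'$ outside a compact set;
\item[(ii)] no two of $M',M'_{\xi_1},\dots,M'_{\xi_r}$ are diffeomorphic.
\end{itemize}
\end{theorem}

\begin{proof}
Take $p$ and $\kappa$ from Lemma~\ref{visible} with $k=m-1$, and apply Lemma~\ref{characters} with this $p$. Choose $\gamma_i\in\Gamma_1$ such that
\begin{equation}\label{dual}
\chi_j(\gamma_i)\ne0\quad\text{if and only if}\quad j=i .
\end{equation}
By Lemma~\ref{characters}(ii), $\gamma_i$ translates along a geodesic $Y_i$. The stabilizer $\Lambda_i$ of $Y_i$ in $\Gamma_1$ is infinite cyclic. A generator of $\Lambda_i$ still satisfies \eqref{dual}, so we may assume that $\Lambda_i=\langle\gamma_i\rangle$. Put $Z_i=\Lambda_i\backslash Y_i$.

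The normal bundle of the circle $Z_i$ is orientable, hence trivial. Proposition~\ref{reglue} gives a diffeomorphism $\phi_i$ of $\partial T_1(Z_i)$. Choose $R$ so that Theorem~\ref{metric} applies to all the pairs $(Z_i,\phi_i)$.

An element of $\bigcap_a\Lambda_i\Gamma_a$ commutes with $\gamma_i$ modulo every $\Gamma_a$. It therefore commutes with $\gamma_i$, and so lies in $\Lambda_i$. By Lemma~\ref{separate}, we can fix $a$ such that $T_R(Z_i)$ embeds in $M_i=\Lambda_i\Gamma_a\backslash X$ for every $i$. Proposition~\ref{reglue} and Theorem~\ref{metric} now give an $\eps$-pinched smooth structure $\zeta_i$ on $M_i$ for which $\zeta_i^*\kappa$ is dual to $Z_i$. Let $M'=\Gamma_a\backslash X$, and let $\xi_i$ be the pullback of $\zeta_i$ along the covering $M'\to M_i$. Pulling back the metrics proves (i).

For (ii), let $\mathcal H\subset H^{m-1}(M';\F_p)$ be the image of cohomology with compact supports. For $y\in\mathcal H$, choose a compactly supported lift $\widetilde y$ and define
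\[
J(y)=\bigl\{\,j:\ \langle\chi_j\cup\widetilde y,[M']\rangle\ne0\,\bigr\}.
\]
By Lemma~\ref{characters}(ii), $\chi_j$ vanishes on the cusps, so it also has a compactly supported lift. Hence $J(y)$ does not depend on $\widetilde y$. By Lemma~\ref{characters}(iii), $J(g^*y)=J(y)$ for every isometry $g$ of $M'$.

The class $\xi_i^*\kappa$ lies in $\mathcal H$, and its pairing with $\chi_j$ is
\[
\pm\deg(M'\to M_i)\,\chi_j(\gamma_i).
\]
The degree is prime to $p$, so \eqref{dual} gives $J(\xi_i^*\kappa)=\{i\}$. Since $J(0)=\emptyset$, the classes $0,\xi_1,\dots,\xi_r$ lie in distinct orbits of the isometry group. Proposition~\ref{orbits} completes the proof.
\end{proof}

\begin{remark}
For $m=12$ we have $\Theta_{11}=\Z/992$ and $p=31$. The exotic structures on quotients of $\CC H^6$ and $\mathbb{H}H^3$ are thus obtained by inserting a homotopy $11$-sphere of order $31$ along closed geodesics.
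\end{remark}

\section{\texorpdfstring{Complex Hyperbolic Manifolds of Complex Dimension $n\equiv3\pmod4$}{Complex Hyperbolic Manifolds of Complex Dimension n = 3 mod 4}}\label{sec:real}

The complex dimensions $n\ge3$ not covered by Theorem~\ref{many} all satisfy $n\equiv3\pmod4$. For these we use a real form, which has codimension $n$, and detect it with a second real form.

Let $\mathcal O=\Z[\sqrt2]$, $E_0=\Q(\sqrt2)$ and $E=E_0(\sqrt{-1})$. The ring $\mathcal O$ is a principal ideal domain in which $3$ is prime. On $E^{n+1}$, with basis $e_0,\dots,e_n$, consider the Hermitian form
\[
h(z)=-\sqrt2\,|z_0|^2+|z_1|^2+\dots+|z_n|^2 .
\]
Let $\Gamma$ be the group of $h$-unitary matrices over $\mathcal O[\sqrt{-1}]$ that are congruent to the identity modulo $3$. It is torsion-free. Since the Galois conjugate of $h$ is definite, $\Gamma$ acts freely and cocompactly on $X=\CC H^n$ (see \cite{Bor63}). The determinant of an element of $\Gamma$ is a root of unity congruent to $1$ modulo $3$, so it equals $1$.

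Let $t$ be the diagonal matrix with the distinct entries
\[
t_j=\frac{1+j\sqrt{-1}}{1-j\sqrt{-1}},\qquad0\le j\le n .
\]
The maps $z\mapsto\overline z$ and $z\mapsto t\overline z$ are antiunitary involutions. Their fixed sets $Y_1$ and $Y_2$ in $X$ are totally geodesic copies of $\R H^n$. A common point of $Y_1$ and $Y_2$ is a negative eigenline of $t$, so it is $[e_0]$. The intersection at this point is transverse, because $t_j\ne t_0$ for $j\ge1$. Put
\[
\Lambda_1=\{g\in\Gamma:\ \overline g=g\},\qquad\Lambda_2=\{g\in\Gamma:\ g\,t\,\overline g^{\,-1}=t\}.
\]
These are arithmetic groups attached to anisotropic quadratic forms over $E_0$, so $\Lambda_i$ acts cocompactly on $Y_i$. It acts through $SO(n,1)$, which preserves the orientation of $\R H^n$ because $n$ is odd. For $a\ge3$, let $\Gamma_a$ be the congruence subgroup of level $a!$ in $\Gamma$.

\begin{lemma}\label{double}
With this notation:
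\begin{itemize}
\item[(i)] $\bigcap_a\Lambda_1\Gamma_a=\Lambda_1$;
\item[(ii)] $\bigcap_a\Lambda_1\Gamma_a\Lambda_2=\Lambda_1\Lambda_2$.
\end{itemize}
\end{lemma}

\begin{proof}
An element of the first intersection is congruent to its complex conjugate modulo every integer. This proves (i).

Let $g$ lie in the second intersection, and let $\widehat{\mathcal O}$ be the profinite completion of $\mathcal O$. By compactness, $g=xy$, where $x$ and $y$ lie in the closures of $\Lambda_1$ and $\Lambda_2$ in $GL_{n+1}(\widehat{\mathcal O}\otimes\Z[\sqrt{-1}])$. Thus $x$ is an isometry of $h$ with entries in $\widehat{\mathcal O}$, it is congruent to the identity modulo $3$, and
\[
t':=g\,t\,\overline g^{\,-1}=x\,t\,x^{-1}.
\]
Let $P_j$ be the coordinate projection onto $e_j$. Since the $t_j$ are distinct, $P_j$ is a polynomial in $t$ with coefficients in $E$. The same polynomial in $t'$ equals $xP_jx^{-1}$. Its entries lie both in $E$ and in $\widehat{\mathcal O}$, and hence in $\mathcal O$. These projections split $\mathcal O^{n+1}$ as an orthogonal sum of rank one modules $\mathcal Ov_j$, and $xe_j=u_jv_j$ for some units $u_j\in\widehat{\mathcal O}^\times$.

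The element $u_j^2=h(e_j)/h(v_j)$ is a unit of $\mathcal O$, and it is a square in every non-archimedean completion of $E_0$. It is therefore the square of a unit of $\mathcal O$. After rescaling $v_j$, we have $u_j^2=1$. After changing the sign of $v_j$ if necessary, the component of $u_j$ at the prime $3$ is $1$.

Let $x_0$ be the matrix with columns $v_j$. It is an isometry of $h$ over $\mathcal O$ and agrees with $x$ at the prime $3$, so $x_0\in\Lambda_1$. It differs from $x$ by a diagonal matrix on the right, so $t'=x_0tx_0^{-1}$. Consequently $y_0=x_0^{-1}g\in\Gamma$ satisfies $y_0\,t\,\overline{y_0}^{\,-1}=t$. Thus $g=x_0y_0\in\Lambda_1\Lambda_2$, which proves (ii).
\end{proof}

\begin{theorem}\label{three}
Let $n\equiv3\pmod4$. For every $\eps$, some finite cover of $\Gamma\backslash\CC H^n$ is homeomorphic but not diffeomorphic to an $\eps$-pinched Riemannian manifold.
\end{theorem}

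\begin{proof}
Put $Z_1=\Lambda_1\backslash Y_1$. The complex structure identifies its normal bundle with its tangent bundle. This bundle is oriented, and it has a nowhere zero section since $n$ is odd. So Proposition~\ref{reglue} applies with $k=n$. Let $R$ be given by Theorem~\ref{metric} for the resulting diffeomorphism.

The elements $g\in\Gamma$ with $Y_1\cap gY_2\ne\emptyset$ form finitely many double cosets $\Lambda_1g\Lambda_2$. By Lemmas~\ref{double} and \ref{separate}, we can choose $a$ so that $\Gamma'=\Lambda_1\Gamma_a$ meets none of them except $\Lambda_1\Lambda_2$, and so that $T_R(Z_1)$ embeds in $M'=\Gamma'\backslash X$. We obtain an $\eps$-pinched smooth structure $\xi$ on $M'$ such that $\xi^*\kappa$ is dual to $Z_1$.

The closed oriented manifold $Z_2=(\Lambda_2\cap\Gamma')\backslash Y_2$ is immersed in $M'$. If $g\in\Gamma'$ and $gY_2$ meets $Y_1$, then
\[
g\in\Lambda_1\Lambda_2\cap\Gamma'=\Lambda_1(\Lambda_2\cap\Gamma').
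\]
It follows that exactly one point of $Z_2$ maps into $Z_1$, namely the image of $[e_0]$, and the intersection there is transverse. Hence
\[
\langle\xi^*\kappa,[Z_2]\rangle=\pm1\in\F_p .
\]
Thus $\xi\ne0$, and Proposition~\ref{orbits} shows that $M'_\xi$ is not diffeomorphic to $M'$.
\end{proof}

Combining Theorems~\ref{many} and \ref{three}, we obtain Theorem~A.

\begin{theorem}\label{all}
For every $X$ of dimension $m\ge6$ and every $\eps$, some closed quotient of $X$ is homeomorphic but not diffeomorphic to an $\eps$-pinched Riemannian manifold.
\end{theorem}

\begin{proof}
For $X=\R H^m$, this is the theorem of \cite{Ont94,FJO98}. For $\CC H^n$ with $n\equiv3\pmod4$, it is Theorem~\ref{three}. In every other case, either $m\ge8$ is divisible by $4$, or $m\ge10$ and $m\equiv2\pmod8$. Then $m+2$ is not a power of $2$. Closed quotients of $X$ exist by \cite{Bor63}, and Theorem~\ref{many} applies to each of them.
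\end{proof}

The following consequences were observed for the earlier examples in \cite{FJ94,AF03,AF05}. They now hold for every non-real hyperbolic space of dimension at least six.

\begin{corollary}\label{sharp}
Let $X\ne\R H^m$, let $M$ be a closed quotient given by Theorem~\ref{all}, and let $W$ be the corresponding exotic manifold.
\begin{itemize}
\item[(i)] $W$ has no metric with sectional curvatures in $[-4,-1]$.
\item[(ii)] If $X=\CC H^n$, then $W$ has no K\"ahler structure.
\item[(iii)] If $X=\mathbb{H}H^n$ or $\mathbb{O}H^2$, then $W$ has no metric with nonpositive curvature operator.
\end{itemize}
\end{corollary}

\begin{proof}
Consider a closed manifold homotopy equivalent to $M$. If its sectional curvatures lie in $[-4,-1]$, then it is isometric to $M$; see \cite{Her91,YZ91} for the complex case and \cite{MSY93} for the other two. If it is K\"ahler and $X=\CC H^n$, then it is biholomorphic or antibiholomorphic to $M$ \cite{Siu80}. If its curvature operator is nonpositive and $X=\mathbb{H}H^n$ or $\mathbb{O}H^2$, then it is homothetic to $M$ \cite{Cor92}. In each case it is diffeomorphic to $M$, whereas $W$ is not.
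\end{proof}

\begin{remark}\leavevmode
\begin{enumerate}
\item A PL $6$-manifold has a unique compatible smooth structure. For $\CC H^3$, the two manifolds in Theorem~\ref{three} are therefore not even PL homeomorphic.
\item When $n+1$ is a power of $2$, our construction for $\CC H^n$ uses a particular arithmetic lattice. We do not prove Theorem~B in these dimensions.
\item We leave open the spaces $\R H^4$, $\R H^5$ and $\CC H^2$. There the boundary of a tube has dimension at most $4$, and Theorem~\ref{KS}(ii) is not available.
\end{enumerate}
\end{remark}

\begin{thebibliography}{BMM73}

\bibitem[AF03]{AF03} C. S. Aravinda and F. T. Farrell, \emph{Exotic negatively curved structures on Cayley hyperbolic manifolds}, J. Differential Geom. \textbf{63} (2003), 41--62.

\bibitem[AF04]{AF04} C. S. Aravinda and F. T. Farrell, \emph{Exotic structures and quaternionic hyperbolic manifolds}, in: Algebraic Groups and Arithmetic, Tata Inst. Fund. Res., Mumbai, 2004, 507--524.

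\bibitem[AF05]{AF05} C. S. Aravinda and F. T. Farrell, \emph{Nonpositivity: curvature vs.\ curvature operator}, Proc. Amer. Math. Soc. \textbf{133} (2005), 191--192.

\bibitem[BB26]{BB26} S. Basu and A. Biswas, \emph{Exotic structures on hyperbolic manifolds via the EO-theory of projective spaces}, arXiv:2610.10070.

\bibitem[BTV95]{BTV95} J. Berndt, F. Tricerri and L. Vanhecke, \emph{Generalized Heisenberg Groups and Damek--Ricci Harmonic Spaces}, Lecture Notes in Math. 1598, Springer, 1995.

\bibitem[BV73]{BV73} J. M. Boardman and R. M. Vogt, \emph{Homotopy Invariant Algebraic Structures on Topological Spaces}, Lecture Notes in Math. 347, Springer, 1973.

\bibitem[Bor63]{Bor63} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

\bibitem[BMM73]{BMM73} G. Brumfiel, I. Madsen and R. J. Milgram, \emph{PL characteristic classes and cobordism}, Ann. of Math. \textbf{97} (1973), 82--159.

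\bibitem[Cor92]{Cor92} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. \textbf{135} (1992), 165--182.

\bibitem[EH96]{EH96} P. Eberlein and J. Heber, \emph{Quarter pinched homogeneous spaces of negative curvature}, Internat. J. Math. \textbf{7} (1996), 441--500.

\bibitem[FJ89]{FJ89} F. T. Farrell and L. E. Jones, \emph{Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. \textbf{2} (1989), 899--908.

\bibitem[FJ93]{FJ93} F. T. Farrell and L. E. Jones, \emph{Nonuniform hyperbolic lattices and exotic smooth structures}, J. Differential Geom. \textbf{38} (1993), 235--261.

\bibitem[FJ94]{FJ94} F. T. Farrell and L. E. Jones, \emph{Complex hyperbolic manifolds and exotic smooth structures}, Invent. Math. \textbf{117} (1994), 57--74.

\bibitem[FJ98]{FJ98} F. T. Farrell and L. E. Jones, \emph{Rigidity for aspherical manifolds with $\pi_1\subset GL_m(\R)$}, Asian J. Math. \textbf{2} (1998), 215--262.

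\bibitem[FJO98]{FJO98} F. T. Farrell, L. E. Jones and P. Ontaneda, \emph{Hyperbolic manifolds with negatively curved exotic triangulations in dimensions greater than five}, J. Differential Geom. \textbf{48} (1998), 319--322.

\bibitem[FJO07]{FJO07} F. T. Farrell, L. E. Jones and P. Ontaneda, \emph{Negative curvature and exotic topology}, Surveys in Differential Geometry XI, Int. Press, 2007, 329--347.

\bibitem[GR70]{GR70} H. Garland and M. S. Raghunathan, \emph{Fundamental domains for lattices in ($\R$-)rank $1$ semisimple Lie groups}, Ann. of Math. \textbf{92} (1970), 279--326.

\bibitem[Her91]{Her91} L. Hern\'andez, \emph{K\"ahler manifolds and $1/4$-pinching}, Duke Math. J. \textbf{62} (1991), 601--611.

\bibitem[Kas15]{Kas15} R. Kasilingam, \emph{Farrell--Jones spheres and inertia groups of complex projective spaces}, Forum Math. \textbf{27} (2015), 3005--3015.

\bibitem[Kas26]{Kas26} R. Kasilingam, \emph{Diffeomorphism classification of smooth structures and tangential homotopy types of $\CC P^m$ for $5\le m\le8$}, arXiv:2604.27521.

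\bibitem[KM63]{KM63} M. A. Kervaire and J. W. Milnor, \emph{Groups of homotopy spheres: I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem[KS77]{KS77} R. C. Kirby and L. C. Siebenmann, \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Ann. of Math. Studies 88, Princeton Univ. Press, 1977.

\bibitem[LS03]{LS03} A. Lubotzky and D. Segal, \emph{Subgroup Growth}, Progress in Math. 212, Birkh\"auser, 2003.

\bibitem[MR81]{MR81} J. J. Millson and M. S. Raghunathan, \emph{Geometric construction of cohomology for arithmetic groups I}, Proc. Indian Acad. Sci. Math. Sci. \textbf{90} (1981), 103--123.

\bibitem[Min23]{Min23} B. Minemyer, \emph{K\"ahler manifolds with an almost $1/4$-pinched metric}, preprint, 2023.

\bibitem[MSY93]{MSY93} N. Mok, Y.-T. Siu and S.-K. Yeung, \emph{Geometric superrigidity}, Invent. Math. \textbf{113} (1993), 57--83.

\bibitem[Mos73]{Mos73} G. D. Mostow, \emph{Strong Rigidity of Locally Symmetric Spaces}, Ann. of Math. Studies 78, Princeton Univ. Press, 1973.

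\bibitem[Nor87]{Nor87} M. V. Nori, \emph{On subgroups of $GL_n(\F_p)$}, Invent. Math. \textbf{88} (1987), 257--275.

\bibitem[Ont94]{Ont94} P. Ontaneda, \emph{Hyperbolic manifolds with negatively curved exotic triangulations in dimension six}, J. Differential Geom. \textbf{40} (1994), 7--22.

\bibitem[Pra73]{Pra73} G. Prasad, \emph{Strong rigidity of $\Q$-rank $1$ lattices}, Invent. Math. \textbf{21} (1973), 255--286.

\bibitem[Rag72]{Rag72} M. S. Raghunathan, \emph{Discrete Subgroups of Lie Groups}, Springer, 1972.

\bibitem[Siu80]{Siu80} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. \textbf{112} (1980), 73--111.

\bibitem[Wei84]{Wei84} B. Weisfeiler, \emph{Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups}, Ann. of Math. \textbf{120} (1984), 271--315.

\bibitem[YZ91]{YZ91} S.-T. Yau and F. Zheng, \emph{Negatively $1/4$-pinched Riemannian metric on a compact K\"ahler manifold}, Invent. Math. \textbf{103} (1991), 527--535.

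\bibitem[Zsi92]{Zsi92} K. Zsigmondy, \emph{Zur Theorie der Potenzreste}, Monatsh. Math. Phys. \textbf{3} (1892), 265--284.

\end{thebibliography}

\end{document}
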